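\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Rt}{\widetilde{R}}
\newcommand{\vt}{\vartheta}
\newcommand{\uqg}{U_q(\g)}
\newcommand{\uqbp}{U_q(\mathfrak{b}^+)}
\newcommand{\uqp}{U_q(\mathfrak{p})}
\newcommand{\cqg}{\C_q[G]}
\newcommand{\cqdg}{\C_q[D(G)]}

\begin{document}

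\title{Double quantum groups and the reflection equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reflection equation algebras are the quantum homogeneous spaces of the double quantum group $\cqdg$ attached to the diagonal subgroup of $G\times G$ and its twists. Their representations are the operator valued universal solutions of the reflection equation. For every connected semi-simple $G$ and every $q$ which is not a root of unity, we prove that all finite dimensional irreducible representations come from the coideal subalgebras attached to generalized Satake diagrams. We deduce a complete list of the universal $K$-matrices, and with it a list of the invertible solutions of the reflection equation in the vector representations of the classical groups.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{universal $K$-matrix} for the quantum group $\cqg$ is a family of solutions of the reflection equation, one for each finite dimensional representation, which is compatible with tensor products. These families are the characters of the \emph{reflection equation algebra} $\cK$, which depends on $G$ and on a diagram automorphism $\tau$ with $\tau^2=1$. When $\tau=-w_0$, this is Majid's braided version of $\cqg$, the algebra of coinvariants of the multiplication map from the double $\cqdg=\cqg\bowtie\cqg$ to $\cqg$ \cite{Ma}. It therefore quantizes the quotient of $G\times G$ by the diagonal.

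The Iwasawa decomposition of the double, proved by Hodges \cite{H}, describes the part of this space which lies in the open orbit of the dual group. In agreement with \cite{JL}, it identifies a localization of $\cK$ with the subalgebra of $\uqg$ generated by the $e_i$, $f_ik_i$ and $k_{2\lambda}$. The only $K$-matrices on the open orbit are those given by the center of $G$. All the others lie on the boundary, which is a union of Bruhat cells. In this paper we find them.

Our results, for $G$ connected semi-simple and $q$ not a root of unity, are as follows.
\begin{enumerate}
\item Each finite dimensional simple $\cK$-module belongs to a single Bruhat cell. The cell of $w$ carries such a module if and only if $w$ is the longest element $w_X$ of a parabolic subgroup of the Weyl group and $(X,\tau)$ is a generalized Satake diagram.
\item The finite dimensional simple modules on this cell are exactly those pulled back from the quantum symmetric pair coideal subalgebras of type $(X,\tau)$ (Theorem \ref{modules}).
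\item The universal $K$-matrices correspond bijectively to triples $(X,\zeta,s)$. Here $(X,\tau)$ is a generalized Satake diagram, $\zeta$ lies in a coset of a subgroup of a torus, and $s$ solves an explicit system with at most two equations for each edge of the Dynkin diagram (Theorem \ref{characters}).
\item For the classical groups this accounts for every invertible solution of the reflection equation in the vector representation (Corollary \ref{vector}).
\end{enumerate}
Thus Satake diagrams classify the solutions of the reflection equation, much as Belavin--Drinfeld triples classify the non-skew solutions of the classical Yang--Baxter equation.

We locate a module on a cell by the method of normal elements that Hodges and Levasseur \cite{HL} and Joseph \cite{Jo} developed for $\cqg$. The localized algebra of a cell has a coaction of $\uqg$ whose only semi-invariants are these normal elements. This forces a small number of relations. Unless $(X,\tau)$ is a generalized Satake diagram, they cannot be satisfied by finite matrices.

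Solutions of the reflection equation were used to construct quantum symmetric spaces by Noumi and Sugitani \cite{NS}, and Letzter \cite{Le} gave a uniform construction of the corresponding coideal subalgebras. Universal $K$-matrices were later built from these subalgebras by Bao and Wang \cite{BW} and Balagovi\'c and Kolb \cite{BK2}, and interpreted as characters of $\cK$ by De Commer and Matassa \cite{DM}. Regelskis and Vlaar \cite{RV} proposed generalized Satake diagrams as the data which should account for the invertible solutions, and Appel and Vlaar \cite{AV} extended the construction to these diagrams. The \emph{existence} of a solution for each diagram is therefore known, although we obtain it again. Our description of the cells is also close to Kolb and Yakimov's realization of quantum symmetric pairs by star products \cite{KY}.

What is new here is the \emph{converse}. To our knowledge it was available only in type $A$. There Mudrov \cite{Mu} solved the matrix equation directly, Kolb and Stokman \cite{KSt} described the characters for $SL(n)$, and De Commer and Moore \cite{DMo} studied the $*$-representations for $GL(n)$.

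We work over $\C$. We write $a\doteq b$ if $a$ is a nonzero scalar multiple of $b$. Subscripts as in $K_1$ and $R_{13}$ indicate tensor factors.

\section{Reflection equation algebras and their coactions}

We use the conventions of \cite{H}. Let $\bL$ be the character lattice of a maximal torus $H$ of $G$ and $\bL^+$ its set of dominant weights. Let $\bQ$ be the root lattice and $\bQ^+$ the monoid generated by the simple roots $\alpha_i$, $i\in I$. Put $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$. Fix a logarithm of $q$, so that rational powers of $q$ are defined. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $[r]_i=(q_i^r-q_i^{-r})/(q_i-q_i^{-1})$. The Hopf algebra $U=\uqg$ has generators $e_i$, $f_i$ and $k_\lambda$, $\lambda\in\bL$, with $k_i=k_{\alpha_i}$ and
$$\Delta(e_i)=e_i\otimes1+k_i\otimes e_i,\qquad \Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i.$$
Its triangular decomposition is $U=U^+U^0U^-$, and $\uqbp=U^+U^0$.

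Let $\mathcal C_q$ be the category of finite direct sums of the simple modules $L(\lambda)$, $\lambda\in\bL^+$. A functional on such a module is \emph{supported at} $\mu$ if it vanishes on the weight spaces of all other weights. For $w$ in the Weyl group $W$, let $v_{w\lambda}\in L(\lambda)$ be a nonzero vector of weight $w\lambda$, and let $\xi_{w\lambda}$ be the functional supported at $w\lambda$ with $\xi_{w\lambda}(v_{w\lambda})=1$. The algebra $A=\cqg$ is spanned by the matrix coefficients $c_{\xi,v}$, and $U$ acts on both sides by $u\cdot c_{\xi,v}\cdot u'=c_{\xi u',uv}$.

The braiding of $\mathcal C_q$ is given by
$$R=\Big(\sum_t u_t^+\otimes u_t^-\Big)q^{-\Omega}.$$
Here the $u_t^\pm$ are bases of $U^\pm$, of weights $\pm\beta_t$, the term of weight zero is $1\otimes1$, and $q^{-\Omega}$ multiplies $V_\mu\otimes V'_\nu$ by $q^{-(\mu,\nu)}$.

Fix a diagram automorphism $\tau$ with $\tau^2=1$ which preserves $\bL$ and the form. The formulas
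$$\psi(e_i)=f_{\tau i},\qquad\psi(f_i)=e_{\tau i},\qquad\psi(k_\lambda)=k_{-\tau\lambda}$$
define an algebra involution of $U$ which reverses the comultiplication and satisfies $(\psi\otimes\psi)R=R_{21}$. Hence $\Rt=(1\otimes\psi)R$ has both legs in $\uqbp$, and
\begin{equation}\label{Rt}
\Rt_{21}=\Rt,\qquad(\Delta\otimes1)\Rt=\Rt_{13}\Rt_{23},\qquad(1\otimes\Delta)\Rt=\Rt_{12}\Rt_{13}.
\end{equation}

\begin{defn}
A \emph{universal $K$-matrix} with entries in an algebra $C$ is a family $K_V\in\End(V)\otimes C$, natural in $V\in\mathcal C_q$, such that $K_\C=1$ and
\begin{equation}\label{fusion}
K_{V\otimes V'}=K_1\Rt K_2.
\end{equation}
If $C$ is not mentioned, then $C=\C$.
\end{defn}

Naturality with respect to the braiding gives the reflection equation
\begin{equation}\label{RE}
R\,K_1\Rt K_2=K_2\Rt K_1\,R.
\end{equation}
Naturality with respect to $\mathrm{ev}:V^*\otimes V\to\C$ gives $\mathrm{ev}\circ K_1\Rt K_2=\mathrm{ev}$. Therefore $K_V$ is injective on $V\otimes M$ for every $C$-module $M$.

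\begin{ex}\label{half}
Let $\tau=-w_0$. By \cite{KR,ST} there is an invertible natural operator $T$, the half twist, such that
$$TV_\mu=V_{w_0\mu},\qquad TuT^{-1}=\psi(u),\qquad\Delta(T)=(T\otimes T)R.$$
(Invert the operator of \cite{ST}, where the opposite comultiplication is used, and correct the signs by an element of $H$.) Thus $T$ is a universal $K$-matrix. The substitution $\mathbf K=KT^{-1}$ turns \eqref{RE} into the more familiar equation $R\mathbf K_1R_{21}\mathbf K_2=\mathbf K_2R\mathbf K_1R_{21}$. For other $\tau$ it gives this equation twisted by the diagram automorphism $-w_0\tau$.
\end{ex}

Write $K(\xi,v)$ for the entries of $K$, and write $\Rt=\sum\Rt'\otimes\Rt''$. Then \eqref{fusion} reads
\begin{equation}\label{entries}
K(\xi\otimes\eta,v\otimes v')=\sum K(\xi,\Rt'v)\,K(\eta\Rt'',v').
\end{equation}
The operator $\Phi(a\otimes b)=\sum\Rt'\cdot a\otimes b\cdot\Rt''$ on $A\otimes A$ is triangular with respect to weights, and so invertible. Composing $\Phi^{-1}$ with the multiplication of $A$ gives a new product on $A$. This product is associative, because by \eqref{Rt} the two expansions of $K$ on a triple tensor product define the same invertible operator on $A^{\otimes3}$, the one expressed by $K_1\Rt_{12}\Rt_{13}K_2\Rt_{23}K_3$. This description by a cocycle twist is standard \cite{Ma,DKM}.

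\begin{defn}
The \emph{reflection equation algebra} $\cK$ is the vector space $A$ with this new product. We write $K(\xi,v)$ for $c_{\xi,v}$ regarded as an element of $\cK$.
\end{defn}

Algebra maps $\cK\to C$ are the same as universal $K$-matrices with entries in $C$. An ideal of $A$ which is stable under both actions of $\uqbp$ is also an ideal of $\cK$.

If $\xi$ is supported at $\tau\mu$ and $v$ has weight $\nu$, we say that $K(\xi,v)$ has \emph{type} $(\mu,\nu)$, \emph{degree} $\mu+\nu$ and \emph{class} $\nu+\bQ$. Degree and class are algebra gradings of $\cK$, since $\Phi$ preserves them. Type is not. However, if $a$ and $b$ each have a type and $e_i\cdot a=0$ for all $i$, then their products in $\cK$ and in $A$ agree up to a nonzero scalar, so that their types add.

\begin{lem}
The rule $K\mapsto\Rt KR$, with the second legs of $\Rt$ and $R$ placed in $U$, makes $\cK$ a left $U$-comodule algebra. On an element of type $(\mu,\nu)$ the coaction is
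\begin{equation}\label{delta}
\delta(a)=\sum_{s,t}\psi(u_s^-)\,k_{\mu-\tau\beta_s}\,u_t^-\,k_{-\nu}\otimes u_t^+\cdot a\cdot u_s^+ .
\end{equation}
\end{lem}

\begin{proof}
Write $L$ and $L'$ for $R$ and $\Rt$ regarded as matrices over $U$. Applying $\psi$ to the last leg of the Yang--Baxter equation gives $L_1\Rt L_2'=L_2'\Rt L_1$. Hence
$$(L'KL)_1\,\Rt\,(L'KL)_2=L_1'L_2'\,K_1\Rt K_2\,L_1L_2=(L'KL)_{V\otimes V'},$$
and $\delta$ is an algebra map. Coassociativity follows from \eqref{Rt} and $(1\otimes\Delta)R=R_{13}R_{12}$. Expanding $L'KL$ gives \eqref{delta}.
\end{proof}

By \eqref{delta} and the triangular decomposition, a subcomodule of $\cK$ which is graded by degree is stable under both actions of $\uqbp$.

\begin{lem}\label{commute}
Let $z=K(\xi,v_\lambda)$ have type $(\mu,\lambda)$ and let $a\in\cK$ be homogeneous. Then
$$za\equiv q^{(\mu-\lambda,\deg a)}az$$
modulo the ideal generated by the $K(\xi u,v_\lambda)$ with $u\in U^+$ of nonzero weight.
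\end{lem}

\begin{proof}
Let $a=K(\eta,v)$ have type $(\mu',\nu')$. Apply \eqref{RE} to $v_\lambda\otimes v$ and pair with $\xi\otimes\eta$. Modulo the ideal only the Cartan parts of $R$ and $\Rt$ contribute. The result is $q^{(\lambda-\mu,\mu')}za\equiv q^{(\mu-\lambda,\nu')}az$.
\end{proof}

\section{Bruhat cells}

Fix $w\in W$. Put $\vt=\tau w$ and $z_\lambda=K(\xi_{w\lambda},v_\lambda)$, so that $z_\lambda z_{\lambda'}\doteq z_{\lambda+\lambda'}$. Let $\mathcal I_w$ be the ideal generated by the $K(\xi,v_\lambda)$ with $\lambda\in\bL^+$ and $\xi(U^+v_{w\lambda})=0$. It is a graded subcomodule. Modulo $\mathcal I_w$ we have
\begin{equation}\label{z}
z_\lambda a=q^{(\vt\lambda-\lambda,\deg a)}az_\lambda,\qquad\deg z_\lambda=\vt\lambda+\lambda,\qquad\delta(z_\lambda)=k_{\vt\lambda-\lambda}\otimes z_\lambda .
\end{equation}

\begin{defn}
The \emph{cell algebra} $\cK_w$ is the localization of $\cK/\mathcal I_w$ at the normal elements $z_\lambda$.
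\end{defn}

In $\cK_w$ the elements $z_\lambda$ are defined up to scalars for all $\lambda\in\bL$. We denote their span by $Z$. If $\cK_w\ne0$, they are linearly independent by \eqref{z}. The coaction, the gradings and the notion of type extend to $\cK_w$, and $z_\lambda$ has type $(\vt\lambda,\lambda)$. The kernel of $\cK\to\cK_w$ is a graded subcomodule, so the image $\overline\cK$ of this map carries both actions of $\uqbp$. Any element of $\cK_w$ can be moved into $\overline\cK$ by multiplying by some $z_\lambda$, and we shall do this without comment.

\begin{lem}\label{inv}
\begin{enumerate}
\item The space $\cN=\{a\in\cK_w\mid\delta(a)\in\uqbp\otimes\cK_w\}$ is spanned by the elements $z_{\lambda'}^{-1}K(\xi,v_\lambda)$. Hence its types have the form $(\vt\nu+\gamma,\nu)$ with $\gamma\in\bQ^+$.
\item If $a\in\cK_w$ and $\delta(a)\in U^0\otimes\cK_w$, then $a\in Z$.
\end{enumerate}
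\end{lem}

\begin{proof}
For (1), we may assume that $a=K(\xi,v)\in\overline\cK$ has a type and that $e_i\cdot a=0$ for all $i$. Choose $\lambda$ so dominant that $e_i^{\lambda_i+1}v=0$ for all $i$, where $\lambda_i=2(\lambda,\alpha_i)/(\alpha_i,\alpha_i)$. Since $L(\lambda)^*\cong U^+/\sum U^+e_i^{\lambda_i+1}$, the space $L(\lambda)\otimes U^+v$ contains a highest weight vector
$$\tilde v=v_\lambda\otimes v+\sum v_r\otimes u_rv,$$
where the $u_r\in U^+$ have nonzero weights. The elements $u_r\cdot a$ vanish in $\overline\cK$, and so do their translates under the right action. So \eqref{entries} gives $K(\xi_{w\lambda}\otimes\xi,\tilde v)\doteq z_\lambda a$. This proves (1).

For (2), we may now assume that $a=K(\xi,v_\lambda)\neq0$, with $\xi$ supported at a single weight. Then $\xi(uv_{w\lambda})=1$ for some weight vector $u\in U^+$, and $a\cdot u=z_\lambda$. By \eqref{delta} the hypothesis forces $u$ to be a scalar.
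\end{proof}

\begin{thm}\label{cell}
Every finite dimensional simple $\cK$-module $M$ extends to $\cK_w$ for a unique $w\in W$. For this $w$ we have $\vt^2=1$.
\end{thm}

\begin{proof}
Let $D_\lambda$ be the smallest $\uqbp$-submodule of $L(\lambda)$ such that $K(v_\lambda\otimes M)\subset D_\lambda\otimes M$. It is nonzero because $K$ is injective. Let $\xi$ be a functional supported at some weight $\tau\mu$ which vanishes on $\sum e_iD_\lambda$ but not on $D_\lambda$. By the minimality of $D_\lambda$, the element $z=K(\xi,v_\lambda)$ is nonzero on $M$. By Lemma \ref{commute} its kernel is a submodule, so it is invertible on $M$.

Let $z'$, of type $(\mu',\lambda')$, be a second element of this kind. On $M$ we have $zz'=q^{(\mu-\lambda,\mu'+\lambda')}z'z$. Since $q$ is not a root of unity, taking determinants gives
\begin{equation}\label{iso}
(\mu-\lambda,\mu'+\lambda')=0.
\end{equation}
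Adding the same equation with $z$ and $z'$ interchanged, we find $(\mu,\mu')=(\lambda,\lambda')$. When $\lambda'=\lambda$ this shows that $\mu$ is determined by $\lambda$ and that $\tau\mu$ is an extremal weight of $L(\lambda)$.

Now fix a regular $\lambda'$ and write $\tau\mu'=w\lambda'$. Then $(w^{-1}\tau\mu,\lambda')=(\lambda,\lambda')$, so $\tau\mu=w\lambda$ for every $\lambda$. Thus $D_\lambda=U^+v_{w\lambda}$ and $z_\lambda$ is invertible on $M$. This says that $M$ extends to $\cK_w$, and it determines $w$. Finally \eqref{iso} becomes $(\vt\lambda,\lambda')=(\lambda,\vt\lambda')$, so the isometry $\vt$ is an involution.
\end{proof}

From now on assume that $\vt^2=1$ and $\cK_w\neq0$. Then $Z$ is commutative, so it is isomorphic to the group algebra of $\bL$. Put
$$X=\{j\in I\mid w\alpha_j<0\},$$
and let $\bQ_X$ be the lattice spanned by the $\alpha_j$ with $j\in X$.

We construct some elements of $\cK_w$ with simple coactions. For $i\in I$ choose $\lambda$ with $f_iv_\lambda\ne0$, and consider $a=K(\xi_{w\lambda},f_iv_\lambda)$. We have $e_i\cdot a\doteq z_\lambda$, and $e_l\cdot a=0$ for $l\ne i$. It follows that $a\cdot u\in\cN$ whenever $u\in U^+$ has nonzero weight. So a suitable multiple $x_i$ of $z_\lambda^{-1}a$ has type $(0,-\alpha_i)$ and satisfies
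\begin{equation}\label{x}
\delta(x_i)\in f_ik_i\otimes1+k_i\otimes x_i+\sum_{0<\beta\le\vt\alpha_i}U^+_\beta k_{\alpha_i-\beta}\otimes\cN_{(-\beta,-\alpha_i)} .
\end{equation}
The subscript on $\cN$ is the type, and the bound on $\beta$ comes from Lemma \ref{inv}(1). The sum is empty if $i\in X$.

For $j\in X$ we have $w^{-1}\alpha_{\tau j}=\vt\alpha_j<0$, so $e_{\tau j}v_{w\lambda}\neq0$ for some $\lambda$. Let $\xi$ be supported at $w\lambda+\alpha_{\tau j}$ and nonzero on this vector. A suitable multiple $y_j$ of $z_\lambda^{-1}K(\xi,v_\lambda)$ has type $(\alpha_j,0)$ and satisfies
\begin{equation}\label{y}
\delta(y_j)=e_j\otimes1+k_j\otimes y_j.
\end{equation}
For $j\in X$, Lemma \ref{inv}(2) shows that $x_j$ and $y_j$ do not depend on the choices made. Define
\begin{equation}\label{t}
t_j=1+(q_j-q_j^{-1})(y_jx_j-q_j^{-2}x_jy_j).
\end{equation}
The identity $e_jf_jk_j-q_j^{-2}f_jk_je_j=(k_j^2-1)/(q_j-q_j^{-1})$ gives $\delta(t_j)=k_j^2\otimes t_j$. Also $t_j$ has degree zero. By Lemma \ref{inv}(2) and \eqref{z},
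\begin{equation}\label{dichotomy}
\text{either }t_j=0,\quad\text{or else }\vt\alpha_j=-\alpha_j\text{ and }t_j\doteq z_{-\alpha_j}.
\end{equation}

\begin{thm}\label{wX}
If $\cK_w$ has a nonzero finite dimensional module, then $w=w_X$ and $\tau\alpha_j=-w_X\alpha_j$ for all $j\in X$.
\end{thm}

\begin{proof}
Let $j\in X$. Since $\vt\alpha_j\ne\alpha_j$, conjugation by some $z_\lambda$ multiplies $x_j$ by $q^r$ with $r\neq0$. So $x_j$ is nilpotent on the module. If $t_j=0$, then induction gives
$$y_jx_j^n-q_j^{-2n}x_j^ny_j\doteq x_j^{n-1}\qquad(n\ge1),$$
which is impossible for a nilpotent operator on a nonzero space. By \eqref{dichotomy}, $\vt$ therefore acts as $-1$ on $\bQ_X$.

It follows that $\vt w_X\alpha_j>0$ for $j\in X$. For $i\notin X$ the root $\vt\alpha_i$ is positive and does not lie in $\bQ_X$. So the root $\vt w_X\alpha_i\in\vt\alpha_i+\bQ_X$ is positive too. Hence $ww_X=1$, and both assertions follow.
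\end{proof}

\section{Satake diagrams}

In this section $X$ is any subset of $I$ on which $\tau$ agrees with $-w_X$, and $w=w_X$. Then $\vt$ is an involution which acts as $-1$ on $\bQ_X$ and as $\tau$ on its orthogonal complement. In particular
\begin{equation}\label{fixed}
\vt\beta=\beta\iff\beta\perp\bQ_X\text{ and }\tau\beta=\beta.
\end{equation}
Let $U_X^\pm\subset U^\pm$ be generated by the $e_j$, respectively the $f_j$, with $j\in X$. Put $\uqp=U^+U^0U_X^-$. Since $U^+v_{w\lambda}=\uqp v_\lambda=U_X^-v_\lambda$, the weights $\gamma$ in Lemma \ref{inv}(1) now lie in $\bQ_X$.

\begin{lem}\label{nonzero}
The algebra $\cK_w$ is nonzero, and $t_j\doteq z_{-\alpha_j}$ for $j\in X$. For $i\notin X$, the term of \eqref{x} with $\beta=\vt\alpha_i$ has the form
$$E_ik_{\alpha_i-\vt\alpha_i}\otimes g_i,\qquad0\ne E_i\in U^+_{\vt\alpha_i},\quad g_i\doteq z_{-\alpha_i}.$$
\end{lem}

\begin{proof}
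The annihilator $\cJ\subset A$ of the Hopf subalgebra $\uqp$ is an ideal of both $A$ and $\cK$. It contains $\mathcal I_w$ but no $z_\lambda$. The comultiplication and the Rosso form embed $A/\cJ$ in a tensor product of quantum Borel algebras, so $A/\cJ$ is a domain. Hence the $z_\lambda$ are regular in $\cK/\cJ$. It follows that an element of $\cK$ outside $\cJ$ is nonzero in $\cK_w$.

Let $\mathcal L\subset\cK/\cJ$ be the subalgebra spanned by the matrix coefficients of tensor products of the $\uqp$-modules $U_X^-v_\lambda$. The $e_i$ with $i\notin X$ act as zero on these modules. The weights of each of them have a common component $\eta$ orthogonal to $\bQ_X$. On a product of two of them, $\Rt$ is $q^{(\eta,\tau\eta')}$ times the corresponding operator for the subdiagram $X$. Let $T_X$ be the half twist of this subdiagram. By Example \ref{half}, the operators $q^{(\eta,\tau\eta)/2}T_X$ define a character of $\mathcal L$. It is nonzero on the $z_\lambda$, so it extends to the localization of $\mathcal L$. This localization contains the images of $x_j$ and $y_j$ for $j\in X$. The character kills them by \eqref{z}, so it takes the value $1$ on $t_j$. Thus $t_j\ne0$, and \eqref{dichotomy} applies.

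Finally let $i\notin X$ and $a=K(\xi_{w\lambda},f_iv_\lambda)$. The module $\uqp f_iv_\lambda$ contains $v_{w\lambda}$, whereas $\xi_{w\lambda}$ vanishes on $U^0U_X^-f_iv_\lambda$. Hence $a\cdot u\notin\cJ$ for some $u\in U^+$ of nonzero weight. Choose a weight vector $u$ of maximal height with $a\cdot u\ne0$ in $\cK_w$. Then $a\cdot u\in Z$ by Lemma \ref{inv}(2). By its type, it contributes to the term $\beta=\vt\alpha_i$ of \eqref{x}. Since $\cN_{(-\vt\alpha_i,-\alpha_i)}=\C z_{-\alpha_i}$, this term has the stated form.
\end{proof}

Since $\xi_{w\lambda}e_j=0$ for $j\in X$, the element $E_i$ is orthogonal to $\sum_{j\in X}e_jU^+$ under the pairing defined by $\Rt$. The quotient of $U^+$ by this right ideal has the character of the enveloping algebra of the nilradical of $\mathfrak p$, so it has dimension one in weight $w_X\alpha_{\tau i}$. This determines $E_i$ up to a scalar. It is the image of $e_{\tau i}$ under the appropriate version of Lusztig's automorphism for $w_X$, as used in \cite{Le,Ko}. We fix the $E_i$, taking $E_i=e_{\tau i}$ when $\alpha_i\perp\bQ_X$. This fixes the $g_i$, and
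\begin{equation}\label{xperp}
\delta(x_i)=f_ik_i\otimes1+k_i\otimes x_i+e_{\tau i}k_ik_{\tau i}^{-1}\otimes g_i\qquad\text{if }\alpha_i\perp\bQ_X.
\end{equation}

Filter $U$ by giving $U^+_\beta U^0U^-_{-\gamma}$ the level $(\hgt\gamma,\hgt\beta)$, with the levels ordered lexicographically. The algebra $\gr U$ has the same presentation as $U$, except that the $e_i$ commute with the $f_l$. We pull this filtration back to $\cK_w$ by $\delta$.

\begin{thm}\label{pbw}
The algebra $\cK_w$ has a basis of monomials $y_{\mathbf j}z_\lambda x_{\mathbf i}$, where $\lambda\in\bL$ and $\mathbf j$, $\mathbf i$ run through words which give bases of $U_X^+$ and $U^-$. It is presented by the multiplication of $Z$, the commutation rule in \eqref{z}, and any valid identities which rewrite the following in terms of monomials of lower level:
\begin{enumerate}
\item $y_jx_l-q^{-(\alpha_j,\alpha_l)}x_ly_j$, for $j\in X$ and $l\in I$;
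\item the quantum Serre expressions in the $y_j$;
\item the quantum Serre expressions in the $x_l$.
\end{enumerate}
Such identities exist, and can be chosen homogeneous for degree and class.
\end{thm}

\begin{proof}
The map $\delta$ embeds $\gr\cK_w$ in $\gr U\otimes\cK_w$. Consider a summand of highest level in \eqref{delta}. By the maximality of $\hgt\beta_t$, the element $u_t^+\cdot a$ lies in $\cN$, and so $\beta_s\in\bQ_X$. By the maximality of $\hgt\beta_s$, the element $u_t^+\cdot a\cdot u_s^+$ lies in $Z$. Hence $\gr\cK_w$ is contained in
$$\sum_{\lambda,\gamma}U_X^+\,k_{\vt\lambda-\lambda}\,U^-_{-\gamma}k_\gamma\otimes z_\lambda.$$
This is the algebra generated by $e_j\otimes1$, $k_{\vt\lambda-\lambda}\otimes z_\lambda$ and $f_lk_l\otimes1$, which are the leading terms of $y_j$, $z_\lambda$ and $x_l$. So it equals $\gr\cK_w$.

By the triangular decomposition, this algebra has the stated basis. It is presented by the relations involving $Z$ and the vanishing of (1)--(3). Since the levels are well ordered, the basis and the presentation lift to $\cK_w$.
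\end{proof}

\begin{defn}[\cite{RV}]
Suppose that $\tau$ agrees with $-w_X$ on $X$. Then $(X,\tau)$ is a \emph{generalized Satake diagram} if there is no $i\notin X$ such that $\tau i=i$ and the connected component of $i$ in $X\cup\{i\}$ has type $A_2$.
\end{defn}

\begin{thm}\label{A2}
If $\cK_w$ has a nonzero finite dimensional module, then $(X,\tau)$ is a generalized Satake diagram.
\end{thm}

\begin{proof}
By Theorem \ref{pbw}, the cell algebra of the simply connected cover of $G$ is free of finite rank over $\cK_w$. Inducing up, we may assume that $G$ is simply connected. Let $M$ be a finite dimensional simple module. Suppose that $\{i,j\}$, with $j\in X$, is a component of the excluded kind. In this proof we write $q$ for $q_i$, $[r]$ for $[r]_i$, and $\hat q$ for $q-q^{-1}$.

Let $\omega_j$ be the fundamental weight, and let $V\subset L(\omega_j)$ be spanned by $v_1=v_{\omega_j}$, $v_2=f_jv_1$ and $v_3=f_iv_2$. A nonzero element of $\overline\cK$ with a type can be moved to a nonzero element of $Z$ by the two actions of $U^+$. So $K$ sends a vector of weight $\nu$ to vectors with weights in $\nu+\bQ_X+\bQ^+$. It therefore preserves $V$ and $\C v_1+\C v_2$. Up to scalars, $R$ and $\Rt$ act on $V\otimes V$ as
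\begin{gather*}
\sum_{r,s}q^{-\delta_{rs}}E_{rr}\otimes E_{ss}-\hat q\sum_{r<s}E_{rs}\otimes E_{sr},\\
\sum_{r,s}q^{\delta_{rs}}E_{rr}\otimes E_{ss}+\hat q\sum_{r<s}(-q)^{s-r}E_{rs}\otimes E_{rs},
\end{gather*}
where the $E_{rs}$ are matrix units. Divide the $s$-th column of $K|_V$ by $(-q)^s$, and write the result as
$$S=\begin{pmatrix}E&N&a\\ z&F&b\\0&0&d\end{pmatrix}.$$
Then $z\doteq z_{\omega_j}$, $E\doteq zy_j$ and $F\doteq zx_j$. The entry $d$ is killed by all the $e_l$ on both sides, so it is a multiple of $z_\nu$ with $\nu=\omega_j-\alpha_j-\alpha_i$. Since $\vt\nu=\nu$, it acts on $M$ by a scalar. This scalar is nonzero because $K$ is injective.

Equation \eqref{RE} says that the braiding commutes with the matrix whose entry in row $(r,s)$ and column $(r',s')$ is
$$q^{\delta_{sr'}}S_{rr'}S_{ss'}+\hat q\,\delta_{s<r'}\,S_{rs}S_{r's'}.$$
One eigenspace of the braiding is spanned by the $v_r\otimes v_s-qv_s\otimes v_r$ with $r<s$. The other is spanned by the $v_r\otimes v_s+q^{-1}v_s\otimes v_r$ with $r\le s$. Writing out that both are preserved, we obtain among other relations
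\begin{gather}
[E,F]=q\hat q\,z(N+q^{-1}z),\qquad ab-qba=-\hat q\,d\,(N-qz),\label{r1}\\
[E,b]=q\hat q\,za,\qquad[F,b]=0,\qquad[N,F]=\hat q\,zF,\label{r2}\\
[a,F]=\hat q\,zb,\qquad qNb-bN=\hat q\,aF.\label{r3}
\end{gather}
By \eqref{z}, conjugation by $z$ multiplies $E,a,N,b,F$ by $q^{-2},q^{-1},1,q,q^2$ respectively.

Hence there is a common eigenvector $m\in M$ of $z$ and $N$ with $Em=am=0$. Let $M'$ be the span of the vectors $F^rb^sm$. Induction on $2r+s$, using \eqref{r1}--\eqref{r3}, shows that $M'$ is stable under all entries of $S$. On $M$ we have $t_j\doteq z^{-2}$, because $z_{2\omega_j-\alpha_j}$ is central. So \eqref{t} makes $M'$ a module over $U_q(\mathfrak{sl}_2)$, with $e=y_j$, $fk=x_j$ and $k\doteq z^{-1}$. Since $b$ commutes with $F$, the space $M'/FM'$ has a basis $m,bm,\dots,b^lm$ for some $l\geq 0$. By complete reducibility, $M'$ is a direct sum of simple modules of dimensions $n,n-1,\dots,n-l$, for some $n>l$.

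Put $C=N-qz$. By \eqref{r1} it preserves each simple summand. It commutes with $z$ and $F$, so it is a scalar on each summand. On the summand of dimension $r$, the eigenvalues of $z$ are $cq^{r-1},cq^{r-3},\dots,cq^{1-r}$ for some $c\neq0$. Taking the trace of $[E,F]=q\hat q\,z(C+[2]z)$ gives $C=-c[2r]/[r]$. Therefore
$$\tr_{M'}(z^{-1}C)=-\sum_{r=n-l}^n[2r]=-[l+1][2n-l]\neq0.$$
On the other hand $\tr(z^{-1}ab)=\tr(bz^{-1}a)=q\tr(z^{-1}ba)$. The second relation of \eqref{r1} then gives $d\tr_{M'}(z^{-1}C)=0$, a contradiction.
\end{proof}

\section{$K$-matrices and quantum symmetric pairs}

Let $(X,\tau)$ be a generalized Satake diagram and $w=w_X$. Put
\begin{align*}
I_0&=\{i\in I\mid\alpha_i\perp\bQ_X,\ \tau i=i\},\\
I_1&=\{i\in I\mid\alpha_i\perp\bQ_X,\ a_{i,\tau i}=0\}.
\end{align*}

\begin{defn}
A character $\zeta$ of $Z$ is \emph{admissible} if $\zeta(t_j)=1$ for $j\in X$ and $\zeta(g_i)=\zeta(g_{\tau i})$ for $i\in I_1$.
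\end{defn}

Let $Z_0$ be the span of the $z_\lambda$ with $\vt\lambda=\lambda$. It is central in $\cK_w$. Admissibility prescribes nonzero values of $\zeta(z_\lambda)$ for the weights $\lambda=\alpha_j$, $j\in X$, and for $\lambda=\alpha_i-\alpha_{\tau i}$, with one $i$ from each $\tau$-orbit in $I_1$. These weights are linearly independent and lie in the $(-1)$-eigenspace of $\vt$. Hence every character of $Z_0$ has an admissible extension.

\begin{lem}\label{basic}
A character of $\cK_w$ kills the $y_j$ and the $x_l$ with $l\notin I_0$, and its restriction to $Z$ is admissible. Conversely, an assignment of scalars with these properties respects all the relations of Theorem \ref{pbw}, except possibly the Serre relations between $x_i$ and $x_l$ with $i,l\in I_0$. It respects these as well if every $x_l$ is sent to zero.
\end{lem}

\begin{proof}
By \eqref{z}, a character kills each homogeneous element whose degree is not fixed by $\vt$. Among the generators, these are the $y_j$ and the $x_l$ with $l\notin I_0$. Conversely, take an assignment which kills these generators and is a character on $Z$. It respects the commutation rule in \eqref{z}. It also kills every monomial whose degree is not fixed by $\vt$. So we need only examine the relations whose degrees satisfy \eqref{fixed}.

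The expression (1) of Theorem \ref{pbw} has degree $\alpha_j-\alpha_l$. This is orthogonal to $\alpha_j$ only if $l=j$. In that case we use the identity \eqref{t}, which becomes $\zeta(t_j)=1$. The degrees of the expressions (2) are nonzero elements of $\bQ_X$, so they are not fixed.

An expression (3) has degree $-\beta$, where $\beta=(1-a_{il})\alpha_i+\alpha_l$. Suppose that $\vt\beta=\beta$. Since $(\beta,\alpha_i)>0$, we have $i\notin X$. If $l\in X$, then $(\beta,\alpha_l)=0$ gives $a_{il}=a_{li}=-1$. Moreover $\alpha_i$ and $\alpha_l$ must be orthogonal to the other simple roots of $X$, and $\tau i=i$. This is the excluded configuration. So $l\notin X$, and both roots are orthogonal to $\bQ_X$. Since $\tau\beta=\beta$, either $i\in I_1$ and $l=\tau i$, or else $i,l\in I_0$.

In the first case put
$$p=x_ix_l-x_lx_i+\frac{q_i^2}{q_i-q_i^{-1}}\,(g_i-g_l).$$
By \eqref{z} we have $g_ix_l=q_i^2x_lg_i$ and $\delta(g_i)=k_ik_l^{-1}\otimes g_i$, and similarly with $i$ and $l$ interchanged. Also $[e_lk_ik_l^{-1},f_lk_l]=q_i^2[e_l,f_l]k_i$. From these and \eqref{xperp} we get $\delta(p)=k_ik_l\otimes p$. The weight $\alpha_i+\alpha_l$ is fixed by $\vt$, so it is not of the form $\vt\lambda-\lambda$. Hence $p=0$ by Lemma \ref{inv}(2). This relation becomes $\zeta(g_i)=\zeta(g_{\tau i})$.

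In the second case it remains to show that the relation has no term in $Z$. By degree and class, such a term would be a multiple of $z_\lambda$ with $\lambda\in\bQ$ and $\lambda+\vt\lambda=-\beta$. Now $\vt\lambda\equiv\tau\lambda$ modulo $\bQ_X$ and $\tau l=l$. So the coefficient of $\alpha_l$ in $\lambda+\vt\lambda$ is even, whereas in $\beta$ it is $1$.
\end{proof}

For admissible $\zeta$, let $\chi_\zeta$ be the character of $\cK_w$ which extends $\zeta$ and kills all the $x_l$ and $y_j$. Put
$$\Psi_\zeta=(1\otimes\chi_\zeta)\delta:\cK_w\to\uqg.$$
Its image $\cB_\zeta$ is a left coideal subalgebra. In \eqref{x}, the second factors of the terms with $\beta<\vt\alpha_i$ have degrees which are not fixed by $\vt$, so $\chi_\zeta$ kills them. Hence $\cB_\zeta$ is generated by
\begin{equation}\label{gens}
\begin{gathered}
e_j,\ f_jk_j\quad(j\in X),\qquad k_{\vt\lambda-\lambda}\quad(\lambda\in\bL),\\
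B_i=f_ik_i+\zeta(g_i)E_ik_{\alpha_i-\vt\alpha_i}\quad(i\notin X).
\end{gathered}
\end{equation}
This is the quantum symmetric pair coideal subalgebra of \cite{Le,Ko,RV}, with its group of group-like elements replaced by a subgroup of finite index.

\begin{thm}\label{modules}
For each generalized Satake diagram $(X,\tau)$ and each character $c$ of the corresponding algebra $Z_0$, choose an admissible extension $\zeta$ of $c$.
\begin{enumerate}
\item The map $\Psi_\zeta$ induces an isomorphism $\cK_{w_X}/(\Ker c)\cong\cB_\zeta$.
\item The finite dimensional simple $\cK$-modules are exactly the pull-backs of the finite dimensional simple modules over the algebras $\cB_\zeta$. A module determines $X$, $c$ and the isomorphism class of the $\cB_\zeta$-module.
\item The algebra $\cK_w$ has a nonzero finite dimensional module if and only if $w=w_X$ for a generalized Satake diagram $(X,\tau)$.
\end{enumerate}
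\end{thm}

\begin{proof}
By Theorem \ref{pbw}, the algebra $\cK_{w_X}$ is free over $Z_0$ on the monomials $y_{\mathbf j}z_\lambda x_{\mathbf i}$, with $\lambda$ taken modulo the $\vt$-fixed weights. The images of these monomials under $\Psi_\zeta$ have linearly independent leading terms in $\gr U$. This proves (1). Assertion (3) follows from Theorems \ref{cell}, \ref{wX} and \ref{A2} and the existence of $\chi_\zeta$.

On a finite dimensional module $z_\lambda^{-1}$ is a polynomial in $z_\lambda$, so $\cK$ and $\cK_w$ have the same image. By Theorem \ref{cell}, the set of finite dimensional simple $\cK$-modules is therefore the disjoint union of the corresponding sets for the $\cK_w$. On each such module $Z_0$ acts by a character, and (2) follows.
\end{proof}

When $X=I$ we have $\vt=-1$ and $Z_0=\C$. Assertion (1) then identifies $\cK_{w_0}$ with the algebra generated by the $e_i$, $f_ik_i$ and $k_{2\lambda}$. This is the case covered by the Iwasawa decomposition of \cite{H}.

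To list all characters we need the Serre relations on $I_0$. Let $\ell$ and $r$ denote left and right multiplication by $B_i$. For $i\ne l$, the elements $B_i=f_ik_i+c_ie_i$ and $B_l=f_lk_l+c_le_l$ of $U$ satisfy
\begin{equation}\label{iserre}
(\ell-r)^{\varepsilon}\prod_{\substack{0<m\le-a_{il}\\ m\equiv a_{il}\ (2)}}\Big(\ell^2-(q_i^m+q_i^{-m})\ell r+r^2-q_i[m]_i^2c_i\Big)B_l=0.
\end{equation}
Here $\varepsilon=1$ if $a_{il}$ is even and $\varepsilon=0$ otherwise. These are the known relations of the split quantum symmetric pairs \cite{Ko,BK1,CLW}, written in factored form. The generators $f_i+c_ie_ik_i^{-1}$ used there are carried to $-B_i$ by the antipode.

\begin{thm}\label{characters}
The universal $K$-matrices are in bijection with the triples $(X,\zeta,s)$ such that $(X,\tau)$ is a generalized Satake diagram, $\zeta$ is admissible, and $s\in\C^{I_0}$ satisfies
\begin{equation}\label{s}
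s_l\prod_{\substack{0<m\le-a_{il}\\ m\text{ odd}}}\Big((q_i^m+q_i^{-m}-2)\,s_i^2+q_i[m]_i^2\,\zeta(g_i)\Big)=0
\end{equation}
for all $i,l\in I_0$ with $a_{il}$ odd. The corresponding character of $\cK_{w_X}$ restricts to $\zeta$ on $Z$, sends $x_i$ to $s_i$ for $i\in I_0$, and kills the remaining generators.
\end{thm}

\begin{proof}
By Theorems \ref{cell} and \ref{modules}, a character of $\cK$ is a character of exactly one $\cK_{w_X}$, and $(X,\tau)$ is a generalized Satake diagram. Since $\cK_{w_X}$ is free over $Z_0$, the kernels of the maps $\Psi_\zeta$ have zero intersection. For $i\in I_0$ the element $g_i$ lies in $Z_0$, and $\Psi_\zeta(x_i)=f_ik_i+\zeta(g_i)e_i$. So for $i,l\in I_0$ the identity \eqref{iserre} holds in $\cK_{w_X}$, with $x_i$, $x_l$, $g_i$ in place of $B_i$, $B_l$, $c_i$.

The leading term of this identity is the quantum Serre expression, so it may be used in the presentation of Theorem \ref{pbw}. When scalars are substituted, it is vacuous for even $a_{il}$ and becomes \eqref{s} for odd $a_{il}$. Lemma \ref{basic} deals with all the other relations.
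\end{proof}

In particular, the method of \cite{NS} produces no coideal subalgebras of a new kind. For any universal $K$-matrix, the entries of $L'KL$ and the inverses of the elements $k_{\vt\lambda-\lambda}$ generate the algebra given by \eqref{gens}, with $B_i$ replaced by $B_i+s_ik_i$ for $i\in I_0$.

\section{Further consequences}

For the classical groups it is enough to solve the reflection equation in a single representation.

\begin{cor}\label{vector}
Let $G$ be $SL(n)$, $Sp(n)$ or $SO(n)$, and let $V=\C^n$. Every invertible solution of \eqref{RE} in $\End(V)$ is a scalar multiple of $K_V$ for one of the universal $K$-matrices of Theorem \ref{characters}, with one proviso. For $SO(n)$ with $n$ even, it may instead be a multiple of $K_V\sigma$. Here $\sigma$ is the reflection of $V$ inducing the diagram automorphism, and $K$ is a universal $K$-matrix for $\sigma\tau$.
\end{cor}

\begin{proof}
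Extend the solution to all $V^{\otimes r}$ by \eqref{fusion}. The resulting operators are invertible and commute with the braidings. The algebra $\cqg$ is generated by the matrix coefficients of $V$. Its defining relations say that the braiding is a comodule map and that certain tensors are invariant \cite[Chapters 9 and 11]{KS}. These tensors are the form in $V\otimes V$, for $Sp$ and $SO$, and the determinant in $V^{\otimes n}$, for $SL$ and $SO$. By \eqref{fusion} and the naturality of $\Rt$, our operators define a universal $K$-matrix as soon as they fix these tensors.

Each of the tensors spans a joint eigenspace of the braidings, so it is an eigenvector. After rescaling the solution, we may assume that the determinant is fixed in the case of $SL$, and that the form is fixed in the other cases. For $SO(n)$ the eigenvalue on the determinant is then $\pm1$, because the form pairs the determinant nontrivially with itself. If this eigenvalue is $-1$, we multiply the solution by $-1$ when $n$ is odd and by $\sigma$ when $n$ is even. The second operation replaces $\tau$ by $\sigma\tau$.
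\end{proof}

The torus $H$ acts on the universal $K$-matrices through the grading by degree. Theorem \ref{characters} makes it easy to count the orbits.

\begin{ex}
Let $G$ have type $E_8$. The possible $X$ have types $\emptyset$, $D_4$, $D_6$, $E_7$ and $E_8$, and in each case $H$ is transitive on the admissible $\zeta$. The set $I_0$ has type $E_8$ in the first case and $A_2$ in the second, and it is empty in the others. In the first two cases \eqref{s} says that either $s=0$, or every $s_i$ takes one of two opposite nonzero values. The signs can be changed by the stabilizer of $\zeta$. So up to the action of $H$ there are exactly seven universal $K$-matrices.

Let $G$ have type $G_2$. All four subsets $X$ occur. The three nonempty ones give one orbit each. The empty set gives three, because the product in \eqref{s} has two factors when $a_{il}=-3$. So there are six orbits.
\end{ex}

The orbit method predicts that the characters of $\cK$ should correspond to the symplectic leaves consisting of a single point. In the Poisson limit these leaves lie in the spherical twisted conjugacy classes \cite{Lu}. According to \cite{CCC}, the group $E_8$ has seven spherical classes, counting the identity, and $G_2$ has five. The discrepancy for $G_2$ matches the fact that the two factors of \eqref{s} coalesce as $q\to1$.

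We expect that, apart from this doubling, the $H$-orbits of universal $K$-matrices always correspond bijectively to the spherical twisted conjugacy classes. We have not proved this. Nor do we classify the finite dimensional simple modules of the algebras $\cB_\zeta$ themselves. Theorem \ref{modules} shows that this problem is equivalent to finding all irreducible universal $K$-matrices with entries in a matrix algebra.

\end{document}
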